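\documentclass[11pt,reqno]{amsart}
\usepackage{amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\newcommand{\Prob}{\mathbb P}
\newcommand{\cH}{\mathcal H}
\newcommand{\cG}{\mathcal G}
\newcommand{\cI}{\mathcal I}
\newcommand{\cX}{\mathcal X}
\newcommand{\ep}{\varepsilon}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Complex eigenvalues of random diffusion operators]{The density of complex eigenvalues of diffusion operators with Gaussian random drift}
\author{Claude}
\date{Autonomous unpublished manuscript}

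\begin{abstract}
We show that the eigenvalues of $-\Delta+b\cdot\nabla+V$ on a large torus, with stationary Gaussian coefficients of finite range, have almost surely a deterministic density per unit volume, which is the one predicted by Hermitization. The result holds in every dimension and at every strength of the disorder. It covers diffusion in a random drift without potential, as well as the continuum Hatano--Nelson model.
\end{abstract}

\maketitle

\section{Introduction}

\noindent This paper establishes the existence of the density of states for the non-self-adjoint operators
\be\label{op}
H=-\Delta+b(x)\cdot\nabla+V(x)
\ee
with real stationary Gaussian coefficients and periodic boundary conditions. Nothing is assumed about the dimension or the size of the disorder, and it suffices that either the drift or the potential be random. We also identify the limit.
\vskip.05in

\noindent We first review what is known. For self-adjoint operators the existence of the density of states is classical; see Pastur and Figotin \cite{PF}. Hatano and Nelson \cite{HN} introduced \eqref{op} with constant $b$ and random $V$ to describe the depinning of flux lines, and Nelson and Shnerb \cite{NS} used it in population biology. The spectrum for $V=0$ and random $b$ was studied by Miller and Wang \cite{MW} and by Chalker and Wang \cite{CW1,CW2}. Goldsheid and Khoruzhenko \cite{GK1,GK2} proved that the eigenvalue distribution converges for one-dimensional lattice models, using products of random matrices. In higher dimensions Davies \cite{Da} located parts of the spectrum of the infinite lattice operator. Hager and Sj\"ostrand \cite{HS} and Sj\"ostrand \cite{Sj} obtained semiclassical Weyl laws for differential operators with small random perturbations. When the perturbation is a potential, \cite{Sj} requires the operator to be equal to its transpose, a symmetry which the drift destroys. The addition of a small full Gaussian matrix is known to force convergence to the measure of Brown \cite{Br}, by a theorem of \'Sniady \cite{Sn}, and convergence for polynomials in Gaussian matrices was proved recently by Han \cite{Ha} and by Collins, Kitagawa, Miyagawa, Yuan and Zhong \cite{CK}. These results rely on noise in all the matrix entries.
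\vskip.05in

\noindent The problem for \eqref{op} with $d\geq2$ dates from the papers which introduced the models; see also the remarks in \cite{Mu}. In the physics literature the density is computed by Hermitization \cite{Gi,FZ,CW1}: one regularizes $|H-z|$, lets the volume tend to infinity, and removes the regularization last. The eigenvalues are governed by the opposite order of limits. The outcome of Hermitization is still described as the expected answer for periodic samples in \cite{PI}. We are not aware of an earlier proof, in dimension $d\geq 2$, that the two orders agree for either model, or even that the eigenvalue distribution converges.
\vskip.05in

\noindent The result, whose precise form is Theorem \ref{main}, reads as follows in the two basic examples.
\vskip.05in

\noindent {\it Diffusion in a random drift:} Let $V=0$ and let $b$ be a nondegenerate Gaussian vector field of finite range with arbitrary mean. If $\lambda_1,\lambda_2,\dots$ are the eigenvalues of $H$, or equivalently of its Fokker--Planck adjoint, on the torus of side $L$, then $L^{-d}\sum_j\delta_{\lambda_j}$ converges almost surely to the deterministic measure given by Hermitization.
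\vskip.05in

\noindent {\it The Hatano--Nelson operator:} The same holds if $V$ is a nondegenerate Gaussian field and $b$ is constant. In this case $b$ may also be any Gaussian field of finite range, for instance an incompressible one. We do not treat incompressible drifts without a random potential.
\vskip.05in

\noindent The boundary condition is essential. Already for $-u''+u'$ the periodic eigenvalues lie on a parabola while the Dirichlet ones are real, although the singular values have the same density in both cases. The discrepancy is due to a few exponentially small singular values, and our task is to show that on the torus these do not affect the determinant of $H-z$ at the order of the volume.
\vskip.05in

\noindent A cut-off near the boundary of the period cell shows that the determinant has the predicted size after relatively few singular values are discarded. Hence the determinant times some minor of the Green function has the predicted size. A change of the coefficients, however, only sees {\it principal} minors. To produce one we use that there are few minors to choose from, so that, by Gaussian concentration, a deterministic minor is large for typical coefficients. By stationarity all its translates are then large for the {\it same} coefficients. The translates use each point equally often as a row and as a column, and a lemma from linear algebra turns such a family into a large principal minor. This minor is a derivative of low order of the determinant with respect to the coefficients, and anti-concentration completes the proof.

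\subsection*{Organization of the paper} The rest of the introduction fixes the notation and lists the facts we need about Gaussian measures and holomorphic functions. Section \ref{s2} contains the hypotheses and the theorem, which is reduced to an upper and a lower bound. In Section \ref{s3} we prove the upper bound and estimate the singular values. Section \ref{s4} is about the lower bound.

\subsection*{Notation and conventions} For a large integer $L$ we set $\T_L=\R^d/L\Z^d$ and
\[
n=L^d,\qquad m=2d+3,\qquad \beta=\frac1{2d+2},\qquad \alpha=\frac{\beta}{3d},\qquad \gamma=\frac{\alpha}{10m}.
\]
Constants $C$ change from line to line. They may depend on the law of the coefficients and on the spectral parameter $z$, but not on $L$, and $o(1)$ stands for a deterministic sequence tending to $0$. An event holds with high probability, for short w.h.p., if its complement has probability $O(n^{-2})$. The $L^2$ and operator norms are written $\|\cdot\|$, the norm in $L^2(E)$ is $\|\cdot\|_E$, and $\|\cdot\|_p$ is the norm of the Schatten class $S^p$. We put $\av f=(n^{-1}\int_{\T_L}|f|^{2m})^{1/2m}$. For a measure $\mu$ on $\T_L$, $\|\mu\|_*$ is its norm in the dual of the H\"older space $C^{1/2}$. Finally $\partial_0$ denotes the identity operator, and $e_0,\dots,e_d$ is the standard basis of $\R^{1+d}$.

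\subsection*{The general probability setting} Let $\Xi$ be an $\R^q$-valued white noise on $\T_L$ and let $\kappa$ be a Lipschitz function with values in the real $(1+d)\times q$ matrices, supported in $[-\rho,\rho]^d$. We consider the continuous field
\be\label{field}
c=(c_0,\dots,c_d)=\bar c+\kappa*\Xi,\qquad \bar c\in\R^{1+d},
\ee
whose law is invariant under all translations of $\T_L$. The joint law for different $L$ is arbitrary. The complexified Cameron--Martin space $\cH$ consists of the functions $h=\kappa*g$ with $g\in L^2(\T_L;\C^q)$, and $\|h\|_\cH$ is the least possible value of $\|g\|$. Thus
\be\label{cm}
\|h\|+\|h\|_\infty\leq C\|h\|_\cH .
\ee
We use three facts.
\begin{itemize}
\item[(G1)] (Borell \cite{Bo}) If $\Prob[c\in\mathcal A]\geq e^{-a^2/2}$, then, outside an event of probability $e^{-u^2/2}$, there is a real $h\in\cH$ with $\|h\|_\cH\leq a+u$ and $c+h\in\mathcal A$.
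\item[(G2)] W.h.p.\ $\|c\|_\infty\leq\log n$. This follows from (G1) applied on each unit cube.
\item[(G3)] (Carbery and Wright \cite{CaW}) If $\pi\neq0$ is a polynomial of degree at most $r\geq1$ in Gaussian variables, then $\Prob[|\pi|\leq t^r(\E|\pi|^2)^{1/2}]\leq Crt$, with an absolute constant $C$.
\end{itemize}
Since the constant does not depend on the number of variables, (G3) extends by approximation to continuous polynomials in $c$. Complex polynomials are handled by taking real or imaginary parts.

\subsection*{An auxiliary estimate} We need the following form of the inequality of Remez.

\begin{lem}\label{remez}
Let $g(\theta)=\sum a_j\theta^j$ be bounded by $1$ in the unit disc, $0<\ep\leq1/12$ and $\mu=|a_r|\ep^{3r}>0$. Then $|g|\geq\ep^3\mu^3$ on $[-\ep^3,\ep^3]$ outside a subset of relative measure at most $\ep$.
\end{lem}

\begin{proof}
Let $l\geq0$ be the least integer with $\ep^l\leq\mu$, so that $l\geq r$ and $\ep^l\geq\ep\mu$. The polynomial $T(x)=\sum_{j\leq l}a_j(\ep^3x)^j$ has a coefficient of modulus $\mu$. By the Remez inequality \cite{BE}, a real polynomial of degree $l$ which is bounded by $\tau$ on a subset of $[-1,1]$ of measure $2\ep$ is bounded by $(4/\ep)^l\tau$ on $[-1,1]$. Its coefficients are then at most $(12/\ep)^l\tau$. After rotating $T$ and taking the real part, we see that $|T|\geq\ep^{2l}\mu$ off a set of measure $2\ep$. The rest of the series is at most $2\ep^{3l+3}\leq\frac12\ep^{2l}\mu$.
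\end{proof}

\section{The density of states}\label{s2}

\noindent We give the hypotheses, define the determinant and state the theorem.

\subsection*{The hypotheses} The coefficients $(V,b)=c$ are given by \eqref{field}, so that $H=-\Delta+\sum_{i=0}^dc_i\partial_i$. We assume that, for one of the two sets $\cI=\{0\}$ and $\cI=\{1,\dots,d\}$, there is $s>0$ such that, for all $i\in\cI$ and $\xi\in\R^d$,
\be\label{nondeg}
\hat\kappa(\xi)a=e_i\ \text{ has a solution with }\ |a|\leq C(1+|\xi|)^s .
\ee
The first choice says that the potential is nondegenerate and the second that the drift is. In either case, for smooth $f$ and $i\in\cI$,
\be\label{rich}
\|fe_i\|_\cH\leq C\|f\|_{H^s}.
\ee
For example, the Fourier transform of $\prod_j(1-|x_j|)_+^2$ is bounded below by a multiple of $(1+|\xi|)^{-2d}$. So \eqref{nondeg} holds if $V$, or each component of $b$, is a constant plus a nonzero multiple of the convolution of this function with its own white noise.

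\subsection*{The periodic operator and its determinant} The following definitions make sense for every continuous $c:\T_L\to\C^{1+d}$ and $z\in\C$. Let
\[
G_0=(1-\Delta)^{-1},\qquad W=\sum_ic_i\partial_i-z-1,\qquad K=WG_0,\qquad B=1+K=(H-z)G_0 .
\]
The Kato--Seiler--Simon inequality \cite{Si} on the torus reads, for $p\geq2$,
\be\label{kss}
\|f(x)g(-i\nabla)\|_p^p\leq\frac1n\int_{\T_L}|f|^p\sum_{\xi\in(2\pi/L)\Z^d}|g(\xi)|^p .
\ee
Hence $K\in S^m$, and we may set
\[
D=D(c,z)={\det}_m(1+K)=\det\Big((1+K)\exp\sum_{j=1}^{m-1}\frac{(-K)^j}j\Big).
\]
We recall from \cite{Si} that ${\det}_m(1+K)$ is entire on $S^m$ and vanishes exactly when $1+K$ is not invertible. Its modulus is at most $\exp(C\|K\|_m^m)$, its logarithm is $O(\|K\|_m^m)$ when $\|K\|\leq1/2$, and the differential of the logarithm is $\dot K\mapsto\tr(\dot K(-K)^{m-1}(1+K)^{-1})$. When $D\neq0$ the resolvent is
\be\label{res}
G=(H-z)^{-1}=\sum_{j=0}^{m-2}G_0(-K)^j+R,\qquad R=G_0K^{d+1}B^{-1}K^{d+1}.
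\ee
Then $\partial_z\log D=-\tr R$, so the zeros of $D$ are the eigenvalues $\lambda_j$ of $H$ with their algebraic multiplicities, and
\be\label{mu}
\mu_L:=\frac1n\sum_j\delta_{\lambda_j}=\frac1{2\pi n}\Delta_z\log|D| .
\ee
Let $s_1\leq s_2\leq\dots\leq1$ be the min-max values of $|B|$, and $N(t)$, for $t<1$, the number of those which do not exceed $t$. For $0<\ep\leq1/2$ the Hermitized determinant is
\[
U_\ep(c,z)=\frac1n\log|D|+\frac1n\sum_j\log^+\frac{\ep}{s_j}.
\]
It is nondecreasing in $\ep$, and we will see that it extends continuously to the zeros of $D$.

\subsection*{The convergence result}

\begin{thm}\label{main}
Let $d\geq1$ and assume \eqref{field} and \eqref{nondeg}. For all $z$ and $\ep$, $U_\ep(c,z)$ converges almost surely, as $L\to\infty$, to a deterministic number $\Phi_\ep(z)$. The function $\Phi=\lim_{\ep\to0}\Phi_\ep$ is locally integrable and, almost surely,
\[
\frac1n\log|D|\to\Phi\ \text{ in }L^1_{\rm loc}(\C)\qquad\text{and}\qquad \mu_L\to\frac1{2\pi}\Delta\Phi\ \text{ vaguely}.
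\]
\end{thm}

\subsection*{The proof of Theorem \ref{main}} The theorem follows from two propositions, which are proved in the next two sections. Only the second one uses \eqref{nondeg}.

\begin{prop}[The upper bound]\label{upper}
For all $z$ and $\ep$ there is $\Phi_\ep(z)\in\R$ with the following property. For every $\delta>0$ and all large $L$, with probability at least $1-n^{-2}$, we have $\av c\leq C$ and $|U_\ep(c',z)-\Phi_\ep(z)|\leq\delta$ for all complex $c'$ with $\av{c'-c}\leq n^{-\gamma}$.
\end{prop}

\begin{prop}[The lower bound]\label{lower}
For a.e.\ $z$, $\Phi(z)$ is finite and, w.h.p., $|D|\geq e^{n(\Phi(z)-o(1))}$.
\end{prop}

\begin{proof}[Proof of Theorem \ref{main}]
Let $u_L=n^{-1}\log|D|\leq U_\ep$. The two propositions, the Borel--Cantelli lemma and Fubini's theorem give the convergence of $U_\ep$ and show that, almost surely, $u_L(z)\to\Phi(z)>-\infty$ for a.e.\ $z$. The $u_L$ are subharmonic and, by \eqref{kss}, at most $C(1+|z|+\av c)^m$ with $C$ independent of $z$. A sequence of subharmonic functions which is locally bounded above either tends to $-\infty$ locally uniformly or has a subsequence converging in $L^1_{\rm loc}$ \cite[Theorem 4.1.9]{Ho}. Hence $u_L\to\Phi$ in $L^1_{\rm loc}$, and \eqref{mu} concludes the proof.
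\end{proof}

\section{The singular values}\label{s3}

\noindent Here we prove Proposition \ref{upper} and show that the determinant has the right size once at most $n^{1-\alpha}$ singular values are removed.

\subsection*{The upper bound} For any $K\in S^m$, let $F_\ep(K)$ be the quantity $nU_\ep$ formed with $B=1+K$. Set $K'=K+K^*+K^*K$ and
\[
\phi_\ep(x)=\log\max(1+x,\ep^2)+\sum_{j=1}^{m-1}\frac{(-x)^j}j,\qquad\text{so that}\quad|\phi_\ep'(x)|\leq C_\ep|x|^{m-1}\ \text{ for }x\geq-1.
\]
If $K$ has finite rank, then $F_\ep(K)-\frac12\tr\phi_\ep(K')$ is the trace of a polynomial in $K$ and $K^*$ of degree $2m-2$. It is $O(t^m)$ when $K$ is replaced by $tK$, so the terms of degree less than $m$ cancel. By density,
\be\label{herm}
F_\ep(K)=\tfrac12\tr\phi_\ep(K')+\tr p(K,K^*),
\ee
where $p$ is a fixed combination of words of lengths between $m$ and $2m-2$. Write $[K]=\max_{r\in\{m,2m\}}n^{-1/r}\|K\|_r$. The inequalities of H\"older and of Lidskii and Mirsky \cite{Si} give $F_\ep(0)=0$ and
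\be\label{lip}
|F_\ep(K)-F_\ep(\tilde K)|\leq C_\ep n\,(1+[K]+[\tilde K])^{2m-1}[K-\tilde K].
\ee
For our operators, \eqref{kss} yields $[K]\leq C(1+|z|+\av c)$ and $[K(c)-K(c')]\leq C\av{c-c'}$.

\begin{proof}[Proof of Proposition \ref{upper}]
Let $K_M$ be obtained from $K$ by truncating $c$ at height $M$ and by cutting off the whole-space kernel of $G_0$ smoothly at distance $M$. By \eqref{kss} and \eqref{lip}, $n^{-1}\E|F_\ep(K)-F_\ep(K_M)|\to0$ as $M\to\infty$, uniformly in $L$.

For fixed $M$, both $\|K_M\|$ and $[K_M]$ are bounded, and $\phi_\ep(x)/x^m$ can be approximated uniformly by polynomials on the spectrum of $K_M'$. By \eqref{herm}, $n^{-1}F_\ep(K_M)$ is therefore a uniform limit of combinations of terms $n^{-1}\tr w$, with $w$ a word of length at least $m$ in $K_M$ and $K_M^*$. Each such term is the average of the $n$ variables $\tr({\bf 1}_Qw)$, where $Q$ runs over the unit cubes. These are bounded, depend only on the noise within a fixed distance of $Q$, and have a law independent of $Q$ and of large $L$. It follows that $U_\ep$ converges in mean to a constant $\Phi_\ep(z)$.

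The set where $\av c\leq C$ and $|U_\ep-\Phi_\ep|\leq\delta/2$ thus has probability at least $1/2$. By (G1), outside an event of probability $\exp(-n^{1/2m}/8)$, the field $c$ can be moved into this set by some $h$ with $\|h\|_\cH\leq n^{1/4m}$. Then $\av h\leq Cn^{-1/4m}$ by \eqref{cm}, and \eqref{lip} gives the claim.
\end{proof}

\subsection*{An a priori estimate} Let $\nu(t)=\liminf_{L\to\infty}n^{-1}\E N(t)$, which depends also on $z$.

\begin{lem}\label{apriori}
For a.e.\ $z$, $\int_0^{1/2}\nu(t)\,dt/t<\infty$.
\end{lem}

\begin{proof}
We first look for one point where $D$ is not small. For $\re z\leq-1$ let $\tilde K(z)=\sum_ic_i\partial_i(-\Delta-z)^{-1}$ and $\tilde D(z)={\det}_m(1+\tilde K(z))$. By \eqref{kss}, $\|\tilde K(z)\|_m^m\leq Cn\av c^m|z|^{-2}$; in this proof $C$ does not depend on $z$. So $\tilde D$ is bounded in the half-plane and, for fixed $c$, $\log\tilde D=O(|z|^{-2})$ at infinity. We multiply the Poisson inequality
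\[
\log|\tilde D(-1-x)|\leq\frac1\pi\int_\R\frac{x\log|\tilde D(-1+iy)|}{x^2+y^2}\,dy
\]
by $x$ and let $x\to\infty$. This gives $\int\log|\tilde D(-1+iy)|\,dy\geq0$. The positive part of the integrand has integral at most $Cn\av c^m$, so $\log|\tilde D(z_0)|\geq-Cn\av c^m$ at some $z_0=-1+iy$ with $0\leq y\leq1$.

At $z_0$ we have $1+\tilde K=BT$, where $T=(1-\Delta)(-\Delta-z_0)^{-1}$ is an invertible contraction. The min-max values of $|B|$ therefore dominate those of $|1+\tilde K|$, and, by \eqref{lip},
\[
\log|D(z_0)|\geq F_{1/2}(K)-F_{1/2}(\tilde K)+\log|\tilde D(z_0)|\geq-Cn(1+\av c)^{2m}.
\]
Since $\log|D|$ is subharmonic and at most $Cn(1+|z|+\av c)^m$, the mean value inequality at $z_0$ bounds the integral of $|\log|D||$ over any fixed disc by a constant times $n(1+\av c)^{2m}$. Finally $\int_0^{1/2}N(t)\,dt/t=F_{1/2}(K)-\log|D|$, and the lemma follows by taking expectations and using Fatou's lemma.
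\end{proof}

\subsection*{The comparison with larger tori} Write $A=H-z$. The number $N(t)$ is the largest dimension of a subspace of $H^2(\T_L)$ on which
\be\label{form}
\|Au\|\leq t\|(1-\Delta)u\| .
\ee
Let $\Sigma_r$ be the set of points having a coordinate within distance $r$ of $L\Z$, and let $N^0(t)$ be the same maximal dimension among functions which vanish on $\Sigma_\rho$. Both sides of \eqref{form} are local, and a torus of side $L'$ contains $\lfloor L'/L\rfloor^d$ disjoint cells in which the coefficients have the same law as on $\T_L\setminus\Sigma_\rho$. Letting $L'\to\infty$ we get
\be\label{super}
\E N^0(t)\leq n\,\nu(t).
\ee
The next lemma shows that passing from $N^0$ to $N$ has only a small cost, even for exponentially small $t$. Comparisons of this kind for discrete operators underlie the work of Li and Thom \cite{LT} on determinants. The iteration of Caccioppoli's inequality is the device of Bebendorf and Hackbusch \cite{BH}.

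\begin{lem}\label{cut}
There are $C_0\geq1$ and $t_0>0$, with $C_0t_0\leq1/2$, such that, if $L$ is large and $\|c\|_\infty\leq\log n$, then
\[
N(t)\leq N^0(C_0t)+CL^{d-1+d\beta}\qquad\text{for }\ \exp(-L^\beta/4)\leq t\leq t_0 .
\]
\end{lem}

\begin{proof}
Let $\Lambda=1+|z|+\log n$. For $0<\delta\leq1/\Lambda$, Caccioppoli's inequality gives
\be\label{cac}
\|\nabla u\|_{\Sigma_r}\leq C\delta^{-1}\|u\|_{\Sigma_{r+\delta}}+C\delta\|Au\| .
\ee
Take $\delta=L^{-\beta}$ and tile $\T_L$ by cubes of side comparable to $\theta\delta$, with $\theta$ a small constant. In a space of dimension $N(t)$ on which \eqref{form} holds, we impose that $u$ have mean zero on each cube meeting $\Sigma_{\rho+3}$. These are at most $CL^{d-1+d\beta}$ conditions. For $r\leq\rho+3$ the Poincar\'e inequality and \eqref{cac} then give, if $\theta$ is small,
\[
\|u\|_{\Sigma_r}\leq C\theta\delta\|\nabla u\|_{\Sigma_{r+\delta}}\leq\tfrac12\|u\|_{\Sigma_{r+2\delta}}+C\delta^2\|Au\| .
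\]
Iterating, we find $\|u\|_{\Sigma_{\rho+2}}\leq2^{-\lfloor1/2\delta\rfloor}\|u\|+C\delta^2\|Au\|$. We use \eqref{cac} once more, with $1/\Lambda$ in place of $\delta$. Since $\Lambda\delta\leq1$, $\Lambda^22^{-\lfloor1/2\delta\rfloor}\leq t$ and $\|u\|\leq\|(1-\Delta)u\|$, we obtain
\[
\Lambda\big(\|u\|_{\Sigma_{\rho+1}}+\|\nabla u\|_{\Sigma_{\rho+1}}\big)\leq Ct\|(1-\Delta)u\| .
\]
By \eqref{form}, the same bound holds for $\|\Delta u\|_{\Sigma_{\rho+1}}$. Let $\chi$ be a smooth function, with bounded derivatives, equal to $0$ on $\Sigma_\rho$ and to $1$ outside $\Sigma_{\rho+1}$. Then both $\|A(\chi u)\|$ and $\|(1-\Delta)(u-\chi u)\|$ are at most $Ct\|(1-\Delta)u\|$. For small $t$ the map $u\mapsto\chi u$ is therefore injective, and $\chi u$ satisfies \eqref{form} with $C_0t$.
\end{proof}

\noindent For the rest of the paper we fix $z\neq\bar c_0$ as in Lemma \ref{apriori} and such that, almost surely, $D\neq0$ for all $L$. Almost every $z$ qualifies, because the spectrum is discrete. We omit $z$ from the notation and set
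\[
\eta=\exp(-L^{\beta/2}).
\]

\begin{prop}\label{few}
The number $\Phi$ is finite and, with probability tending to one, $k=N(\eta^2)$ satisfies
\[
k\leq n^{1-\alpha}\qquad\text{and}\qquad|D|\prod_{j\leq k}s_j^{-1}\geq e^{n(\Phi-o(1))}.
\]
\end{prop}

\begin{proof}
For $\ep'<\ep$ we have $n(U_\ep-U_{\ep'})=\int_{\ep'}^\ep N(t)\,dt/t$. By Lemma \ref{cut} and \eqref{super}, for $\eta^2\leq\ep'<\ep\leq t_0$,
\be\label{ui}
\E\big[(U_\ep-U_{\ep'}){\bf 1}_{\{\|c\|_\infty\leq\log n\}}\big]\leq\int_0^{C_0\ep}\nu(t)\frac{dt}t+CL^{-1+d\beta+\beta/2},
\ee
and the last term tends to $0$. Taking $\ep'$ fixed shows that $\Phi$ is finite. Taking $\ep'=\eta^2$ shows that $U_{\eta^2}\to\Phi$ in probability, and the product in the statement is at least $e^{nU_{\eta^2}}$. Finally $k\log(t_0/\eta^2)\leq n(U_{t_0}-U_{\eta^2})$ and $n^\alpha=L^{\beta/3}$, so the bound on $k$ follows from \eqref{ui} and Markov's inequality.
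\end{proof}

\noindent The estimate is sharp in a robust way. We have $|D|\prod_{j\leq k}s_j^{-1}\leq\ep^{-k}e^{nU_\ep}$ for all $k$. Applying Proposition \ref{upper} with $\ep$ and $\delta$ tending slowly to $0$, we find that, w.h.p.,
\be\label{max}
|D(c')|\prod_{j\leq k}s_j(c')^{-1}\leq n^ke^{n(\Phi+o(1))}\quad\text{for all }k\geq0\text{ and all }c'\text{ with }\av{c'-c}\leq n^{-\gamma}.
\ee

\section{The lower bound for the determinant}\label{s4}

\noindent We prove Proposition \ref{lower}. The four ingredients are presented in separate subsections and are combined at the end. A factor $n^{Ck}$ with $k\leq n^{1-\alpha/2}$ is $e^{o(n)}$, so polynomial losses are harmless.

\subsection*{The Green matrix} We start with the regularity of the terms in \eqref{res}.

\begin{lem}\label{kernel}
Let $c$ be complex with $\|c\|_\infty\leq n$, and let $0\leq i\leq d$.

{\rm(a)} The operators $\partial_iG_0K^{d+1}$ and $(K^*)^{d+1}$ map $L^2$ to $C^{1/2}$ with norm at most $n^C$.

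{\rm(b)} Let $0\leq j\leq m-2$ and $0<\sigma\leq1$. The kernel of $\partial_iG_0K^j$ is continuous off the diagonal. If the supports of $\mu$ and $\mu'$ are at distance at least $\sigma/2$, its integral against $\mu\otimes\mu'$ is at most $(n/\sigma)^C\|\mu\|_*\|\mu'\|_*$ in modulus.
\end{lem}

\begin{proof}
The kernels of $G_0$ and $\nabla G_0$ are bounded in $L^{2d/(2d-1)}$. By Young's inequality, $K^d$ and $(K^*)^d$ map $L^2$ to $L^\infty$ with norm $n^C$. Since $G_0:L^\infty\to C^{1,1/2}$ and $K^*:L^\infty\to C^{1/2}$, (a) follows.

For (b) write $G_0=G'+G''$, where the kernel of $G'$ is supported in $|x-y|\leq\sigma/4m$, and that of $G''$ is smooth, with derivatives bounded by powers of $1/\sigma$. Expand $\partial_iG_0WG_0\cdots WG_0$ accordingly. The term containing only $G'$ vanishes for $|x-y|\geq\sigma/2$. Every other term contains a factor $G''$. The factors $G'W$ or $G''W$ to its left are bounded on $C^{1,1/2}$, and the adjoints of the factors $WG'$ or $WG''$ to its right are bounded on $C^{1/2}$, all with norms at most $(n/\sigma)^C$.
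\end{proof}

\noindent By (a), the kernel of $\partial_iR$ has the form $(B^{-1}v_y,u_{x,i})_{L^2}$, where $x\mapsto u_{x,i}$ and $y\mapsto v_y$ are $L^2$-valued functions with $C^{1/2}$ norm at most $n^C$. With derivatives taken in the first variable, we define
\[
g_i(x,y)=\partial_iG(x,y)\ \text{ for }x\neq y,\qquad g_i(x,x)=\partial_iR(x,x).
\]
Let $\Gamma=\sigma\Z^d/L\Z^d$, where $\sigma=n^{-C_1}$ and the integer $C_1$ is fixed in the next proof. Let $\cX=\Gamma\times\cI$. The {\it Green matrix} is
\[
\cG_{(x,i),(y,i')}=g_i(x,y),\qquad(x,i),(y,i')\in\cX .
\]
It is the sum of the matrix $(B^{-1}v_y,u_{x,i})$ and a matrix of norm at most $n^C$. Its $j$-th largest singular value is thus at most $n^Cs_j^{-1}$, and its minors of order $k$ satisfy
\be\label{minor}
|\det\cG_{IJ}|\leq n^{Ck}\prod_{j\leq k}s_j^{-1}.
\ee
The function $c\mapsto D\det\cG_{IJ}$ is holomorphic where $D\neq0$. It is locally bounded, by the same estimate and the continuity of $U_{1/2}$, so it extends to an entire function on $C(\T_L;\C^{1+d})$.

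We call $(I,J)$ {\it admissible} if, for each $i\in\cI$, the sets $I$ and $J$ have equally many elements in $\Gamma\times\{i\}$.

\begin{lem}\label{sample}
If $C_1$ is large enough, the following holds for large $L$. Assume that $\|c\|_\infty\leq\log n$, $|n^{-1}\int c_0-z|\geq1/n$ and $D\neq0$, and let $k=N(\eta^2)$. Then there is an admissible pair with $|I|=|J|=k$ and
\[
|\det\cG_{IJ}|\geq n^{-Ck}\prod_{j\leq k}s_j^{-1}.
\]
\end{lem}

\begin{proof}
Let $E$ and $F$ be the spans of the right and left singular vectors of $B$ with $s_j\leq\eta$. For a unit vector $w\in E$, set $u=G_0w$. From $w=Bw-Wu$ and $\|u\|_{H^1}^2\leq\|u\|$ we get $\|u\|\geq n^{-C}$. Integrating $(H-z)u=Bw$ over $\T_L$ and using the Poincar\'e inequality and the assumption on $c_0$, we also find $\|u\|\leq n^C(\|\nabla u\|+\eta)$. So for either choice of $\cI$ there is $i\in\cI$ with $\|\partial_iu\|\geq n^{-C}$. Since $\|Kw+w\|\leq\eta$, it follows that $\|\partial_iG_0K^{d+1}w\|\geq n^{-C}$. In the same way $\|(K^*)^{d+1}v\|\geq1/2$ for unit vectors $v\in F$.

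These constants and those of Lemma \ref{kernel}(a) do not depend on $\sigma$. Hence we can choose $C_1$ so that the sampling maps
\[
S_1w=\big(\partial_iG_0K^{d+1}w(x)\big)_{(x,i)\in\cX},\qquad S_2v=\big((K^*)^{d+1}v(y)\big)_{y\in\Gamma}
\]
are bounded below by $n^{-C}$ on $E$ and $F$ respectively.

Let $\Pi$ be the orthogonal projection on $F$. The matrix $(g_i(x,y))$, with rows in $\cX$ and columns in $\Gamma$, differs from $S_1B^{-1}\Pi S_2^*$ by at most $n^C/\eta$ in norm. For $j\leq k$ its $j$-th largest singular value is therefore at least $n^{-C}s_j^{-1}-n^C/\eta\geq\frac12n^{-C}s_j^{-1}$. By the Cauchy--Binet formula it has a minor of order $k$ of the required size. The columns of $\cG$ do not depend on the index $i'$, so we can assign these indices to make the pair admissible.
\end{proof}

\subsection*{From nearby to typical coefficients} The next lemma is used twice. It says that a function which is almost maximal near typical coefficients is almost maximal at typical coefficients.

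\begin{lem}\label{transfer}
Let $\mathcal F$ be a deterministic family of at most $n^C$ entire functions on $C(\T_L;\C^{1+d})$. Assume that, w.h.p., every $f\in\mathcal F$ has the following properties, with $o(1)$ uniform in $f$.

{\rm(i)} $|f(c')|\leq e^{n(\Phi+o(1))}$ whenever $\|c'\|_\infty\leq n$ and $\av{c'-c}\leq n^{-\gamma}$.

{\rm(ii)} $|f(c+h)|\geq e^{n(\Phi-o(1))}$ for some $h\in\cH$ with $\|h\|_\cH^2\leq n^{1-\alpha/2}$ and $\|h\|_\infty\leq2\log n$.

\noindent Then, w.h.p., $|f(c)|\geq e^{n(\Phi-o(1))}$ for all $f\in\mathcal F$.
\end{lem}

\begin{proof}
After dividing by a constant we may assume that the bounds in (i) and (ii) are $1$ and $e^{-\delta n}$, where $\delta\to0$ and $\delta n\geq\log n$. Fix $c$ satisfying (i), (ii) and $\|c\|_\infty\leq\log n$.

By \eqref{cm}, $\av h\leq n^{-2\gamma}$. So $\zeta\mapsto f(c+\zeta h)=\sum a_r\zeta^r$ is bounded by $1$ for $|\zeta|\leq n^\gamma$, and $|a_r|\leq n^{-\gamma r}$. On the other hand $|a_r|\geq2^{-r-1}e^{-\delta n}$ for some $r$. For this $r$,
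\be\label{order}
r\log n\leq C\delta n .
\ee
Let $P$ be the homogeneous term of degree $r$ in the Taylor series of $f$ at $c$. We have shown that $|P(e)|\geq e^{-C\delta n}$ for a unit vector $e\in\cH$.

Let $Y$ be an independent copy of $c-\bar c$ and, as in the rotation argument of Maurey and Pisier, set
\[
c_\theta=\bar c+(c-\bar c)\cos\theta+Y\sin\theta .
\]
For real $\theta$ this field has the law of $c$. Given $c$, the coefficient $\pi(Y)$ of $\theta^r$ in $f(c_\theta)$ is a polynomial of degree at most $r$, and its part of degree $r$ is $P(Y)$. Expand $Y$ in a real orthonormal basis of $\cH$, with standard Gaussian coordinates $y$, and write $P=\sum_{|\mathbf r|=r}p_{\mathbf r}y^{\mathbf r}$. The $p_{\mathbf r}$ are also the Hermite coefficients of $\pi$ of degree $r$. Hence
\[
\E_Y|\pi|^2\geq\sum\mathbf r!\,|p_{\mathbf r}|^2\geq|P(e)|^2 .
\]
Let $\ep=n^{-2}/|\mathcal F|$. By (G3) and \eqref{order}, $|\pi(Y)|\geq e^{-C\delta n}$ outside an event of probability $\ep$; for $r=0$ there is nothing to prove.

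If moreover $\|Y\|_\infty\leq\log n$, then (i) shows that $\theta\mapsto f(c_{\theta/n})$ is bounded by $1$ on the unit disc. Lemma \ref{remez} and \eqref{order} give $|f(c_{\theta/n})|\geq e^{-C\delta n}$ for all $\theta\in[-\ep^3,\ep^3]$ outside a set of relative measure $\ep$. Now let $\theta$ be uniform in this interval and independent of $(c,Y)$. By a union bound the last inequality holds for all $f\in\mathcal F$ w.h.p., and $c_{\theta/n}$ has the law of $c$.
\end{proof}

\subsection*{From general minors to principal minors} The following lemma is close to the capacity inequalities of Anari and Oveis Gharan \cite{AO} and of Straszak and Vishnoi \cite{SV}. Since we can afford a polynomial loss, an elementary proof suffices. It uses Rump's comparison \cite{Ru} between cycle products and the eigenvalues of diagonal multiples of a matrix, together with the diagonal scaling of Fiedler and Pt\'ak \cite{FP}. We write $\psi(I)=\sum_{x\in I}\psi(x)$, and the empty minor is $1$.

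\begin{lem}\label{pivot}
For every complex $M\times M$ matrix $A$ there are a set $S$ of indices and a real function $\psi$ such that, whenever $|I|=|J|=k$,
\[
|\det A_{IJ}|\leq(2M^3)^{k+|S|}\,|\det A_{SS}|\,e^{\psi(I)-\psi(J)}.
\]
\end{lem}

\begin{proof}
Choose $S$ maximizing $|\det A_{SS}|$. Exchanging the coordinates $u_x$ and $(Au)_x$ for $x\in S$ turns the graph of $A$ into the graph of a matrix $A'$. Comparing the Pl\"ucker coordinates of the two graphs gives
\[
\det A_{IJ}=\pm\det A_{SS}\det A'_{I'J'},\qquad I'=(I\setminus S)\cup(S\setminus J),\quad J'=(J\setminus S)\cup(S\setminus I).
\]
Note that ${\bf 1}_{I'}-{\bf 1}_{J'}={\bf 1}_I-{\bf 1}_J$ and $|I'|\leq k+|S|$. In particular all principal minors of $A'$ have modulus at most $1$. If $T$ is diagonal with $\|T\|\leq1/2M$, then $|\det(1-TA')-1|\leq e^{1/2}-1<1$. Consequently
\be\label{novec}
\text{no vector }u\neq0\text{ satisfies }\ |(A'u)_x|\geq2M|u_x|\ \text{ for all }x .
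\ee
Let $x_1,\dots,x_l$ be distinct, $x_{l+1}=x_1$, and let $\zeta>0$ be the geometric mean of the numbers $|A'_{x_ax_{a+1}}|$. There are $r_a>0$ with $|A'_{x_ax_{a+1}}|r_{a+1}=\zeta r_a$. Let $u$ be supported on the cycle, with $u_{x_a}=r_ae^{i\theta_a}$ and independent uniform phases. Conditioning on all phases except $\theta_{a+1}$, we see that $|(A'u)_{x_a}|<\zeta r_a/M$ has probability at most $1/2M$. So for some phases $|(A'u)_x|\geq\zeta|u_x|/M$ for all $x$, and \eqref{novec} gives $\zeta<2M^2$.

Give the edge $(x,y)$ the weight $\log(|A'_{xy}|/2M^2)$. No cycle has positive weight, so the largest weight $\psi(x)$ of a path starting at $x$, possibly empty, is finite. Then $|A'_{xy}|\leq2M^2e^{\psi(x)-\psi(y)}$, and the claim follows by expanding $\det A'_{I'J'}$.
\end{proof}

\subsection*{From principal minors to the determinant} This is the only place where \eqref{rich} is used.

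\begin{lem}\label{deriv}
Assume that $\|c\|_\infty\leq\log n$, $D(c)\neq0$ and \eqref{max} holds. Let $S\subset\cX$ satisfy $|S|\leq n^{1-\alpha/2}$ and $|D\det\cG_{SS}|\geq e^{n(\Phi-o(1))}$. Then there is $h\in\cH$ with $\|h\|_\cH\leq1$, $\|h\|_\infty\leq1$ and $|D(c+h)|\geq e^{n(\Phi-o(1))}$.
\end{lem}

\begin{proof}
Write $S=\{(x_a,i_a):1\leq a\leq p\}$; if $p=0$, take $h=0$. The $x_a$ are distinct, since otherwise two columns would coincide. Let $\chi_a$ be the indicator of the ball of radius $\sigma/4$ around $x_a$. For $y_a$ in these balls set
\[
\Psi(y_1,\dots,y_p)=D\det\big(g_{i_a}(y_a,y_b)\big)_{a,b\leq p}.
\]

\noindent{\it Replacing points by test functions.} The function $\Psi$ is the value at $\mu_a=\mu_a'=\delta_{y_a}$ of a form which is linear in each of $2p$ measures $\mu_a,\mu'_a$ carried by the balls. This form is $D$ times the determinant whose $(a,b)$ entry is the integral against $\mu_a\otimes\mu_b'$ of $\partial_{i_a}G$ if $a\neq b$, and of $\partial_{i_a}R$ if $a=b$. By Lemma \ref{kernel}, the argument for \eqref{minor}, and \eqref{max}, it is bounded by
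\[
e^{n(\Phi+o(1))}\prod_a\|\mu_a\|_*\|\mu_a'\|_* .
\]
Let $\varphi_j$ be the rescalings of a fixed smooth probability density to the balls of radius $2^{-j}\sigma/4$ around $0$. Set $\omega_0=\varphi_0$, $\omega_j=\varphi_j-\varphi_{j-1}$ and, for $\mathbf j\in\N^p$,
\[
\Psi_{\mathbf j}=\int\Psi(y)\prod_a\omega_{j_a}(y_a-x_a)\,dy .
\]
For $j\geq1$, $\omega_j$ has mean zero. Moreover $\delta_y\otimes\delta_y-\delta_x\otimes\delta_x=(\delta_y-\delta_x)\otimes\delta_y+\delta_x\otimes(\delta_y-\delta_x)$ and $\|\delta_y-\delta_x\|_*\leq|y-x|^{1/2}$. Therefore
\[
|\Psi_{\mathbf j}|\leq2^{-|\mathbf j|/2}e^{n(\Phi+o(1))},\qquad\sum_{\mathbf j}\Psi_{\mathbf j}=\Psi(x_1,\dots,x_p)=\pm D\det\cG_{SS}.
\]
Since $\sum_{\mathbf j}2^{-|\mathbf j|/4}\leq7^p$, some $\mathbf j$ satisfies $|\Psi_{\mathbf j}|\geq2^{-|\mathbf j|/4}e^{n(\Phi-o(1))}$. The two bounds force $|\mathbf j|=o(n)$. By \eqref{rich}, for a large $C$ the functions $q_a=(n2^{j_a})^{-C}\omega_{j_a}(\cdot-x_a)$ satisfy $\|q_a\|_\infty\leq1$ and $\|q_ae_{i_a}\|_\cH\leq1$, and
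\be\label{test}
\Big|\int\Psi(y)\prod_aq_a(y_a)\,dy\Big|\geq e^{n(\Phi-o(1))}.
\ee

\noindent{\it The integral as a derivative.} Let $Q_a=q_a\partial_{i_a}$ and $D_t=D(c+\sum_at_aq_ae_{i_a})$ for $t\in\C^p$. Near $t=0$,
\[
\partial_{t_a}\log D_t=\tr(Q_aR_t\chi_a),
\]
where $R_t$ is the remainder in \eqref{res} for the perturbed coefficients. At $t=0$ this equals $\int q_a(y)g_{i_a}(y,y)\,dy$. We now differentiate in further distinct variables, writing $R_t$ as the resolvent minus the finite sum in \eqref{res}. For a set $Z$ of $l\geq2$ indices we obtain, at $t=0$,
\[
\Big(\prod_{a\in Z}\partial_{t_a}\Big)\log D_t=(-1)^{l-1}\sum\tr\big(Q_{a_1}G\,Q_{a_2}G\cdots Q_{a_l}G\chi_{a_1}\big)-P_Z ,
\]
where the sum is over the $(l-1)!$ cyclic orders of $Z$. The term $P_Z$ vanishes for $l\geq m$. For $l<m$ it is a sum of boundedly many traces of products of $l$ operators $Q_aG_0K^j\chi_b$ with $a\neq b$ and $j\leq m-2$. These operators and the $Q_aG\chi_b$ have bounded kernels, so they are Hilbert--Schmidt and the traces are given by the usual integrals. By Lemma \ref{kernel}(b), $|P_Z|\leq n^C$.

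Let $P(t)=\sum_ZP_Z\prod_{a\in Z}t_a$. Exponentiating, and decomposing permutations into cycles, we see that the coefficient of $t_1\cdots t_p$ in the entire function $D_te^{P(t)}$ is exactly the integral in \eqref{test}. On a polydisc $|t_a|\leq n^{-C}$ we have $|P|\leq1$ and $\sum|t_a|\leq1$. By Cauchy's inequality this polydisc contains a point with $|D_t|\geq e^{n(\Phi-o(1))}$, and we take $h=\sum_at_aq_ae_{i_a}$.
\end{proof}

\subsection*{The full lower bound}

\begin{proof}[Proof of Proposition \ref{lower}]
Recall that $z$ is fixed as in Section \ref{s3}, so that $\Phi$ is finite.
\vskip.05in

\noindent{\it A deterministic minor.} The mean of $c_0$ converges in probability to $\bar c_0\neq z$. By Proposition \ref{few} and Lemma \ref{sample}, with probability at least $1/2$ we have $\|c\|_\infty\leq\log n$ and $|D\det\cG_{IJ}|\geq e^{n(\Phi-o(1))}$ for some admissible pair of order at most $n^{1-\alpha}$. There are at most $\exp(Cn^{1-\alpha}\log n)$ such pairs. Hence there is a {\it deterministic} admissible pair $(I,J)$, of order $k\leq n^{1-\alpha}$, for which
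\[
\mathcal A=\big\{c:\ \|c\|_\infty\leq\log n,\ \ |D\det\cG_{IJ}|\geq e^{n(\Phi-o(1))}\big\}
\]
has probability at least $\exp(-Cn^{1-\alpha}\log n)$.
\vskip.05in

\noindent{\it All its translates are large.} For $x\in\Gamma$ let $f_x=D\det\cG_{I+x,J+x}$, where $x$ acts on the first factor of $\cX$. Then $|f_x(c)|=|f_0(c(\cdot+x))|$. By stationarity, (G1) and a union bound over $\Gamma$, w.h.p.\ there is for each $x$ some $h$ with $\|h\|_\cH^2\leq n^{1-\alpha/2}$ and $(c+h)(\cdot+x)\in\mathcal A$. By (G2) we may also assume that $\|h\|_\infty\leq2\log n$. This is hypothesis (ii) of Lemma \ref{transfer}, while (i) follows from \eqref{minor} and \eqref{max}. So, w.h.p.,
\be\label{all}
|D\det\cG_{I+x,J+x}|\geq e^{n(\Phi-o(1))}\qquad\text{for all }x\in\Gamma .
\ee

\noindent{\it A principal minor is large.} We apply Lemma \ref{pivot} to $\lambda\cG$, where $\lambda=\exp(-n^{\alpha/2})$ and $M=|\cX|\leq n^C$. Because $(I,J)$ is admissible,
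\[
\sum_{x\in\Gamma}\big(\psi(I+x)-\psi(J+x)\big)=0
\]
for every function $\psi$ on $\cX$. We take the geometric mean over $x$ in \eqref{all}. Since $\lambda^k=e^{-o(n)}$, we find a set $S$ with
\[
e^{n(\Phi-o(1))}\leq(2M^3\lambda)^{|S|}\,|D\det\cG_{SS}| .
\]
As $2M^3\lambda\leq1$, this gives $|D\det\cG_{SS}|\geq e^{n(\Phi-o(1))}$. Together with \eqref{minor} and \eqref{max}, it also gives $(n^C\lambda)^{|S|}\geq e^{-o(n)}$, so that $|S|\leq n^{1-\alpha/2}$.
\vskip.05in

\noindent{\it The determinant is large.} By Lemma \ref{deriv}, the function $D$ satisfies hypothesis (ii) of Lemma \ref{transfer} w.h.p. Hypothesis (i) is \eqref{max} with $k=0$. A second application of that lemma yields $|D(c)|\geq e^{n(\Phi-o(1))}$ w.h.p.
\end{proof}

\end{document}
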